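\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Davenport--Lewis conjecture holds in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite quadratic form in four variables that is not proportional to a rational form. We prove that the gaps between consecutive values of $Q$ at integer points tend to zero. This was previously known in five or more variables. For Diophantine forms we also prove the asymptotic formula for the number of integer points with $T<Q[x]\le T+\delta$. In contrast with higher dimensions, this formula fails for a residual set of forms.
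\end{abstract}
\maketitle

\section{Introduction}

Let $Q$ be a real symmetric $d\times d$ matrix and write $Q[x]=x^{\top}Qx$. We call $Q$ \emph{irrational} if it is not a real multiple of an integer matrix. If $Q$ is irrational, nondegenerate and indefinite, and $d\ge3$, then $Q[\Z^d]$ is dense in $\R$. This is the Oppenheim conjecture, proved by Margulis \cite{Mar}. For positive definite $Q$ the set $Q[\Z^d]$ is discrete, and the analogous question is whether the gaps between its consecutive elements tend to zero.

\subsection*{Previous results}
Davenport and Lewis \cite{DL} conjectured in 1972 that the gaps tend to zero for all irrational positive definite forms with $d\ge5$. Bentkus and G\"otze \cite{BG} proved this for $d\ge9$, and G\"otze \cite{Got} proved it for $d\ge5$. Buterus, G\"otze, Hille and Margulis \cite{BGHM} gave another, effective, proof for $d\ge5$. These papers show that the number of lattice points in a shell $T<Q[x]\le T+\delta$ is asymptotic to the volume of the shell.

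For $d\le2$ the gaps do not tend to zero, because there are only $O(T)$ values up to $T$. To our knowledge, the cases $d=3$ and $d=4$ have remained open. Four variables is the square-root barrier: the typical size $T^{d/4}$ of the theta series equals the size $T^{d/2-1}$ of the main term. The proof in \cite{BGHM} uses a moment of order $\beta$ with $2/d<\beta\le1/2$, and this range is empty for $d=4$. The recent theta-function results of Kim, Marklof and Welsh \cite{KMW} and of Kim and Yeon \cite{KY} concern, respectively, special indefinite forms in six variables and systems of $R$ integral forms in more than $4R$ variables.

\subsection*{New results}
We settle the case $d=4$. From now on $Q$ is a positive definite $4\times4$ matrix, and
\[
N_Q(T,\delta)=\#\{x\in\Z^4: T<Q[x]\le T+\delta\},\qquad c_Q=\pi^2(\det Q)^{-1/2}.
\]
The volume of the shell is asymptotic to $c_Q\delta T$.

\begin{thm}\label{t:gaps}
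Let $Q$ be irrational, and let $\delta,\eps>0$. For all sufficiently large $T$,
\[
T^{1-\eps}\le N_Q(T,\delta)\ll_{Q,\delta}T\log T .
\]
In particular, the gaps between consecutive elements of $Q[\Z^4]$ tend to zero.
\end{thm}

So the gaps in the Laplace spectrum of every irrational flat $4$-torus tend to zero. An irrational form in more variables is irrational on some sublattice of rank $4$, so Theorem \ref{t:gaps} also contains the original conjecture.

Let $\|\cdot\|$ be the operator norm, and let $0<\eta<1$. Call $T\ge2$ \emph{$\eta$-exceptional} if there are an integral symmetric matrix $G$ and $\alpha\in\R$ with
\begin{equation}\label{e:exc}
\|G\|\le T^{\eta},\qquad \|Q-\alpha G\|\le T^{-1+\eta}.
\end{equation}
Call $Q$ \emph{Diophantine} if there are $c,\kappa>0$ such that $\|Q-\alpha G\|\ge c\|G\|^{-\kappa}$ for all $\alpha\in\R$ and all integral symmetric $G\neq0$. This holds if some ratio $Q_{ij}/Q_{11}$ is irrational and not a Liouville number. So it holds for almost all $Q$, and for all irrational $Q$ with algebraic entries. If $Q$ is Diophantine and $\eta<1/(1+\kappa)$, then no large $T$ is $\eta$-exceptional.

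\begin{thm}\label{t:asym}
For every $Q$, $\delta>0$ and $0<\eta<1$, we have
\[
N_Q(T,\delta)\sim c_Q\,\delta\,T
\]
as $T\to\infty$ through values that are not $\eta$-exceptional. In particular, if $Q$ is Diophantine, this holds as $T\to\infty$ without restriction.
\end{thm}

For $d\ge5$ irrationality alone implies the asymptotic formula. For $d=4$ it does not even imply a lower bound of the right order.

\begin{thm}\label{t:baire}
For all $Q$ in a dense $G_\delta$ set of positive definite matrices,
\[
\liminf_{T\to\infty}N_Q(T,1)/T=0,\qquad \limsup_{T\to\infty}N_Q(T,1)/T=\infty .
\]
\end{thm}

We obtain no rate of decay for the gaps, and the case $d=3$ remains open.

\subsection*{Method and credits}
Our approach resembles the one that Gorodnik \cite{Gor} used for pairs consisting of a quadratic and a linear form. He applies Ratner's theorem to a small group that is far from maximal, such as $\mathrm{SO}(2,1)\subset \mathrm{SL}_4$, and does not require the orbit to be dense. Instead he shows that each possible orbit closure either gives the conclusion, or makes a space of invariant forms rational, contrary to the irrationality hypothesis.

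A definite form has compact stabilizer, so we use the copy of $\mathrm{SL}_2(\R)$ in $\mathrm{Sp}_8(\R)$ that commutes with the stabilizer. It enters through the theta series, as in \cite{Got,BGHM} and in Marklof's work \cite{Mkl}. The proof has three parts.

\begin{enumerate}
\item Every orbit closure gives cancellation in the bounded part of the theta integral (Section \ref{s:ratner}). This beats the square-root barrier by a factor $o(1)$. The averaging device is Venkatesh's \cite{Ven}.
\item The unbounded part is negligible unless the space of $\mathrm{SL}_2$-invariant quadratic forms on $\R^8$ is almost rational, and this forces \eqref{e:exc} (Sections \ref{s:lat}--\ref{s:ui}). We use the height inequalities of Eskin, Margulis and Mozes \cite{EMM1} and the linearization technique of Dani and Margulis \cite{DM}. The principle that a critical moment is governed by almost null subspaces, to be handled by an avoidance estimate, comes from \cite{EMM2,Kim,KMW}.
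\item For exceptional $T$ we solve $G[x]=n$ in a small cap by Kloosterman's method \cite{Klo}, after choosing $n$ by a character sum estimate (Section \ref{s:exc}). Dichotomies of this kind appear for indefinite forms in \cite{LM,BGHM}.
\end{enumerate}

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, and $|S|$ for the Lebesgue measure of $S\subset\R$. In Sections \ref{s:lat}--\ref{s:ui} we fix $Q$ and an interval $I=[-L,L]$ with $L\ge1$. Implied constants there may depend on $Q$ and $L$. We put $y_*=\|Q^{-1}\|$.

\section{A family of symplectic lattices}\label{s:lat}

For $\tau=t+iy$ with $y>0$, and $w=(m,n)\in\R^4\times\R^4$, put
\[
z_\tau(w)=y^{-1/2}\bigl(\tau Q^{1/2}m+Q^{-1/2}n\bigr)\in\C^4,\qquad
|w|_\tau^2=|z_\tau(w)|^2=yQ[m]+y^{-1}Q^{-1}[tQm+n].
\]
The lattice $\Z^8$ has covolume $1$ for the Euclidean norm $|\cdot|_\tau$. Let $\lambda_1(\tau)\le\dots\le\lambda_8(\tau)$ be its successive minima, and put
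\[
h_k=(\lambda_1\cdots\lambda_k)^{-1},\qquad h_0=1 .
\]
Changing $t$ shears the real and imaginary parts of $z_\tau$, and changing $y$ rescales them. So the norms, and the successive minima, at $t+iy$ and $t'+iy'$ agree up to the factor
\begin{equation}\label{e:lip}
\bigl(1+|t-t'|/y\bigr)\max(y/y',\,y'/y)^{1/2}.
\end{equation}

The symplectic form $\omega(w,w')=m\cdot n'-n\cdot m'$ equals $-\operatorname{Im}\bigl(z_\tau(w)^*z_\tau(w')\bigr)$. Hence $|\omega(w,w')|\le|w|_\tau|w'|_\tau$, and the integer vectors of norm less than $1$ span an isotropic subspace. Subspaces of dimensions $j$ and $9-j$ cannot be $\omega$-orthogonal, so $\lambda_j\lambda_{9-j}\ge1$. By Minkowski's second theorem $\lambda_j\lambda_{9-j}\asymp1$. In particular,
\begin{equation}\label{e:mink}
\lambda_4\ll1,\qquad\lambda_5\ge1,\qquad\lambda_8\ll\lambda_1^{-1}.
\end{equation}
For a rational subspace $W$, let $d_\tau(W)$ be the covolume of $W\cap\Z^8$ in $W$. If $W$ is spanned by independent vectors attaining $\lambda_1(\tau),\dots,\lambda_k(\tau)$, then $d_\tau(W)^{-1}\asymp h_k(\tau)$ with absolute constants.

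For a symmetric matrix $B$, put
\[
W_B=\{(m,-Bm):m\in\R^4\},\qquad \widetilde B=Q^{-1/2}BQ^{-1/2}.
\]

\begin{lem}\label{l:roots}
Let $W$ be a rational isotropic subspace of dimension $k$, and let $\tau_0=t_0+iy_0$. There are $\zeta_1,\dots,\zeta_k\in\{\operatorname{Im}\zeta\le0\}\cup\{\infty\}$ with the following property. For $0<\gamma\le1$, $|s|\le1$ and $\tau(s)=t_0+y_0s+i\gamma y_0$,
\begin{equation}\label{e:prod}
d_{\tau(s)}(W)^{-1}\le d_{\tau_0}(W)^{-1}\gamma^{k/2}\prod_{j=1}^k\kappa_j(s),\qquad
\kappa_j(s)=\frac{|\tau_0-\zeta_j|}{|\tau(s)-\zeta_j|},
\end{equation}
where $\kappa_j=1$ if $\zeta_j=\infty$. Moreover,
\begin{equation}\label{e:kappa}
\kappa_j(s)\le1+\frac{2y_0}{|\tau(s)-\zeta_j|},\qquad
\int_{-1}^1\kappa_j(s)^\beta\,ds\ll_\beta\gamma^{1-\beta}\quad(\beta>1).
\end{equation}
If $k=4$ and all $\zeta_j$ are finite, then $W=W_B$ for a rational symmetric $B$, and the $\zeta_j$ are the eigenvalues of $\widetilde B$.
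\end{lem}

\begin{proof}
Let the columns of $\binom MN$ be a basis of $W\cap\Z^8$. Put $Z(\tau)=\tau Q^{1/2}M+Q^{-1/2}N$ and $Z_0=Z(\tau_0)$. Since $W$ is isotropic, $Z(\tau)^*Z(\tau)$ is real and positive definite, with determinant $y^kd_\tau(W)^2$. The polynomial $p(\tau)=\det(Z_0^*Z(\tau))$ has degree at most $k$. By Cauchy--Binet and Cauchy--Schwarz,
\[
\frac{|p(\tau)|}{|p(\tau_0)|}\le\frac{y^{k/2}d_\tau(W)}{y_0^{k/2}d_{\tau_0}(W)} .
\]
This is \eqref{e:prod}, if the $\zeta_j$ are the roots of $p$ together with $k-\deg p$ copies of $\infty$.

We have $(\tau_0-\bar\tau_0)Z(\tau)=(\tau-\bar\tau_0)Z_0+(\tau_0-\tau)\overline{Z_0}$. Since $Z_0^*Z_0$ is real, $|\overline{Z_0}c|=|Z_0c|>0$ for $0\ne c\in\C^k$. If $\operatorname{Im}\tau>0$, then $|\tau_0-\tau|<|\tau-\bar\tau_0|$, and therefore $c^*Z_0^*Z(\tau)c\neq0$. So $p$ has no root in the upper half-plane.

The first bound in \eqref{e:kappa} is the triangle inequality. It implies the second, because $\operatorname{Im}(\tau(s)-\zeta_j)\ge\gamma y_0$. If $k=4$, then $p$ is a constant multiple of $\det Z(\tau)$. It has degree $4$ exactly when $M$ is invertible, and then we take $B=-NM^{-1}$.
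\end{proof}

\begin{lem}\label{l:moment}
$\displaystyle\sup_{0<y\le y_*}\int_I\lambda_1(t+iy)^{-7/4}\,dt<\infty$.
\end{lem}

\begin{proof}
We follow the method of \cite{EMM1}. Let $\beta=7/4$. For $0<\gamma<1$ and $K\ge1$, to be chosen, put
\[
\mathcal Af(t+iy)=\frac12\int_{-1}^1f(t+ys+i\gamma y)\,ds,\qquad f_k=K^kh_k^{\beta/k},\qquad F=f_1+\dots+f_4 .
\]
Then $h_k^\beta\le K^{-k^2}F^k$ for $0\le k\le4$. By \eqref{e:lip}, the norms at $\tau=t+iy$ and at the points $t+ys+i\gamma y$ agree up to the factor $R=2\gamma^{-1/2}$. In particular $\mathcal Af_k\le R^\beta f_k$. Fix $\tau$ and $1\le k\le4$.

Suppose first that $R^2\lambda_k<\min(1,\lambda_{k+1})$ at $\tau$. The span $W$ of the first $k$ minimal vectors at $\tau$ is isotropic. It is also the span of the first $k$ minimal vectors at each point $t+ys+i\gamma y$. Lemma \ref{l:roots} and the inequality $\prod_j\kappa_j^{\beta/k}\le\sum_j\kappa_j^\beta$ give
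\[
\mathcal Af_k(\tau)\ll\gamma^{\beta/2}\gamma^{1-\beta}f_k(\tau)=\gamma^{1/8}f_k(\tau),
\]
with an absolute constant. Fix $\gamma$ so small that this gives $\mathcal Af_k(\tau)\le F(\tau)/8$.

Now suppose that $R^2\lambda_k\ge\min(1,\lambda_{k+1})$. If $k\le3$, then $\lambda_{k+1}\ll_\gamma\lambda_k$ by \eqref{e:mink}. So $h_k^2\ll_\gamma h_{k-1}h_{k+1}$, which gives $f_k^{2k}\ll_\gamma K^{-2}F^{2k}$. Fix $K$ so large that again $\mathcal Af_k(\tau)\le F(\tau)/8$. If $k=4$, then $\lambda_4\ge R^{-2}$. So $f_4\ll F^{3/4}$, and $\mathcal Af_4(\tau)\le F(\tau)/8+O(1)$.

Thus $\mathcal AF\le F/2+O(1)$ everywhere. For any interval $J$, with $J'=J+[-y,y]$, we get
\[
\int_JF(t+i\gamma y)\,dt\le\int_{J'}\mathcal AF(t+iy)\,dt\le\frac12\int_{J'}F(t+iy)\,dt+O(|J'|).
\]
Iterate until the height lies in $(\gamma y_*,y_*]$. The intervals stay in a fixed compact set, and $F$ is continuous. So $\int_IF(t+iy)\,dt\ll1$. Finally, $\lambda_1^{-\beta}\le F$.
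\end{proof}

\section{Resonances are sparse unless the form is almost rational}\label{s:sparse}

Let $0<Y\le y_*$ and $\rho>0$. Call $t\in I$ \emph{$(Y,\rho)$-resonant} if there is a rational symmetric matrix $B\ne0$ such that
\begin{itemize}
\item[(R1)] $\|\widetilde B-t\,\mathrm{Id}\|\le\rho Y$;
\item[(R2)] $W_B$ contains four linearly independent integer vectors $w$ with $|w|_{t+iY}\le1$.
\end{itemize}

\begin{pro}\label{p:sparse}
There are an absolute constant $C$ and a number $X_0=X_0(Q,L)$ with the following property. If $X\ge X_0$, $0<Y\le y_*$ and $0<\rho\le X^{-C}$, then at least one of the following holds.
\begin{itemize}
\item[(a)] The $Y$-neighbourhood of the set of $(Y,\rho)$-resonant points has measure $O(1/X)$.
\item[(b)] There are an integral symmetric $G$ and $\alpha\in\R$ with $\|G\|\le X^C$ and $\|Q-\alpha G\|\le X^C\rho Y$.
\end{itemize}
\end{pro}

\begin{proof}
Exponents written $O(1)$, and the constants $C_1,C_2$ below, are absolute and independent of $C$. We take $C$ large in terms of them, and then $X_0$ large. Note that (R1) implies $\|B-tQ\|\ll\rho Y$.

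Suppose first that $Y\ge X^{-2}$. If no point is resonant, (a) holds. Otherwise let $t$ be resonant, and let the vectors in (R2) be the columns of $\binom MN$. Their entries are $O(X)$, and $B=-NM^{-1}$. So $G=(\det M)B$ is a nonzero integral symmetric matrix of norm $O(X^4)$, and $\|B\|\gg X^{-4}$. Hence $|t|\gg X^{-4}$ and $\|Q-B/t\|\ll X^4\rho Y$. This gives (b). From now on we assume $Y<X^{-2}$.

\smallskip
\emph{Step 1: quadratic forms on $\R^8$.}
Put $a=Q^{1/2}m$ and $b=Q^{-1/2}n$. Every real quadratic form $q$ in $(m,n)$ can be written uniquely as
\[
q=a^\top\Omega b+a^\top R_0a+a^\top R_1b+b^\top R_2b,
\]
with $\Omega=\Omega(q)$ antisymmetric and $R_0,R_1,R_2$ symmetric. The coordinates $u=Y^{1/2}a$, $v=Y^{-1/2}(ta+b)$ are orthonormal for $|\cdot|_{t+iY}$. In them,
\[
q=u^\top\Omega v+u^\top S_0u+u^\top S_1v+v^\top S_2v,
\]
where
\begin{equation}\label{e:S}
S_0=(R_0-tR_1+t^2R_2)/Y,\qquad S_1=R_1-2tR_2,\qquad S_2=YR_2 .
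\end{equation}
Write $S(t,q)=(S_0,S_1,S_2)$. We use $|\cdot|$ for Hilbert--Schmidt norms. The component $\Omega(q)$ does not depend on $t$. Indeed, the forms $a^\top\Omega b$ make up the $6$-dimensional space of $\mathrm{SL}_2(\R)$-invariant forms.

Let $\cK=\{t\in I:\lambda_1(t+iY)\ge1/X\}$. By Lemma \ref{l:moment}, $|I\setminus\cK|\ll1/X$. For $t\in\cK$ we have $\lambda_8\ll X$, so $\Z^8$ has a basis of vectors of norm $O(X)$ at $t+iY$. The covolume is $1$. Therefore:
\begin{itemize}
\item[($*$)] for $t\in\cK$, the change of coordinates between this basis and $(u,v)$, and its inverse, have entries at most $X^{O(1)}$.
\end{itemize}

\smallskip
\emph{Step 2: three resonances give a rational space of almost invariant forms.}
Let $t\in\cK$. Suppose that $t_1,t_2,t_3$ are resonant, with matrices $B_1,B_2,B_3$, and that
\begin{equation}\label{e:triple}
|t_j-t|\le XY,\qquad|t_j-t_k|\ge Y\quad(j\ne k).
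\end{equation}
Let $\cE$ be the space of quadratic forms that vanish on $W_{B_1}$, $W_{B_2}$ and $W_{B_3}$. Its dimension is at least $36-3\cdot10=6$.

Put $s_j=(t-t_j)/Y$. On $W_{B_j}$ the vector $u$ is arbitrary, and $|v-s_ju|\le\rho|u|$ by (R1). So for $q\in\cE$,
\[
|S_0+s_jS_1+s_j^2S_2|\ll\rho X\bigl(|\Omega(q)|+|S(t,q)|\bigr)\qquad(j=1,2,3).
\]
Lagrange interpolation gives $|S(t,q)|\ll\rho X^3(|\Omega(q)|+|S(t,q)|)$. Since $\rho X^3$ is small,
\begin{equation}\label{e:close}
|S(t,q)|\ll\rho X^3|\Omega(q)|\qquad(q\in\cE).
\end{equation}
Thus $\Omega$ is injective on $\cE$, and so maps $\cE$ bijectively onto the antisymmetric matrices.

The twelve vectors given by (R2) have norm at most $1+X$ at $t+iY$. In the basis from ($*$), the space $\cE$ is therefore defined by linear equations with integer coefficients of size at most $X^{O(1)}$. By Cramer's rule and ($*$), there is an absolute $C_1$ such that
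\begin{equation}\label{e:height}
\cE\text{ has a basis of forms }q\in\Z[m,n]\text{ with }|\Omega(q)|\le X^{C_1}.
\end{equation}

Call any space $\cE$ of quadratic forms \emph{admissible} if it satisfies \eqref{e:height} and $\Omega$ maps it bijectively onto the antisymmetric matrices. For admissible $\cE$ and $t'\in\R$, let $\phi_\cE(t')$ be the Hilbert--Schmidt norm of the linear map $\Omega(q)\mapsto S(t',q)$, $q\in\cE$. By \eqref{e:S}, $\phi_\cE^2$ is a polynomial of degree at most $4$. The space constructed above is admissible, and $\phi_\cE(t)\ll\rho X^3$ by \eqref{e:close}.

\smallskip
\emph{Step 3: isolation.}
We claim that there is an absolute $C_2\ge C_1+1$ such that, with $\sigma=X^{-C_2}$, for each $t\in\cK$ at most one admissible $\cE$ has $\phi_\cE(t)<\sigma$.

Two such spaces would give seven linearly independent integral forms with $|\Omega(q)|\le X^{C_1}$ and $|S(t,q)|\le\sigma X^{C_1}$. Since $\Omega$ takes values in a space of dimension $6$, the exterior product of the seven vectors $(\Omega(q),S(t,q))$ has norm $O(\sigma X^{7C_1})$. By integrality and ($*$), this norm is at least $X^{-O(1)}$. This is a contradiction if $C_2$ is large.

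\smallskip
\emph{Step 4: a space that is almost invariant along all of $I$.}
Suppose that $\cE$ arises in Step 2 from a point $t$ with $|t|\ge2/X$, and that $\phi_\cE<\sigma$ on all of $I$. We show that (b) holds.

Let $q$ be a member of the basis \eqref{e:height}. Evaluating $S_0$ at $-1,0,1\in I$ gives $|R_0|,|R_2|\ll\sigma X^{C_1}Y\le1/X$. The forms $q(m,0)$ and $q(0,n)$ have integer coefficients, so they vanish. Thus every $q\in\cE$ has $R_0=R_2=0$. By \eqref{e:S}, it also has $|R_1|\le\sigma|\Omega(q)|$.

Let $\mathcal B$ be the set of symmetric $B$ such that all $q\in\cE$ vanish on $W_B$. The forms in $\cE$ are bilinear in $m$ and $n$. So $\mathcal B$ is a linear space, defined by equations with integer coefficients of size $O(X^{C_1})$. It contains $B_1\neq0$.

If $\dim\mathcal B\ge2$, then some $B\in\mathcal B$ has $\operatorname{tr}\widetilde B=0$ and $|\widetilde B|=1$. For $q\in\cE$ we have $a^\top(\Omega+R_1)\widetilde Ba=0$ for all $a$. Taking the symmetric part, we get
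\[
|\Omega\widetilde B-\widetilde B\Omega|=|R_1\widetilde B+\widetilde BR_1|\le2\sigma|\Omega|
\]
for every antisymmetric $\Omega$. A symmetric matrix that commutes with all antisymmetric matrices is scalar. By compactness, the displayed inequality is therefore impossible for small $\sigma$.

Hence $\mathcal B=\R B_1$. By Cramer's rule it is spanned by an integral $G$ with $\|G\|\le X^{O(1)}$. Also $|t_1|\ge2/X-XY\ge1/X$, so $\|Q-B_1/t_1\|\ll X\rho Y$. This gives (b).

\smallskip
\emph{Step 5: the measure estimate.}
Assume that (b) fails. Let $\mathcal T$ be a maximal set of resonant points at mutual distances at least $Y$. Partition $I$ into equal intervals of length between $XY/2$ and $XY$. Let $U$ be the union of those that contain at least three points of $\mathcal T$. The measure in (a) is at most
\[
4Y\,\#\mathcal T\ll1/X+|U| .
\]
Let $\cK'$ be the set of $t\in\cK$ such that $|J\cap\cK|\ge|J|/2$ for every interval $J$ with $t\in J\subset I$. By the Hardy--Littlewood maximal inequality, $|I\setminus\cK'|\ll1/X$. It remains to bound the measure of $U'=\{t\in U\cap\cK':|t|\ge2/X\}$.

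For $t\in U'$ there are resonant points satisfying \eqref{e:triple}. Step 2 gives an admissible $\cE$ with $\phi_\cE(t)\ll\rho X^3$, and in particular $\phi_\cE(t)<\sigma$. Let $J$ be the component of $\{t'\in I:\phi_\cE(t')<\sigma\}$ that contains $t$. By Step 4, $J\ne I$, so $\sup_J\phi_\cE=\sigma$.

Consider the distinct pairs $(\cE,J)$ obtained in this way. By Step 3 the sets $J\cap\cK$ are pairwise disjoint. Each $J$ meets $\cK'$, so $\sum|J|\le2|I|$. A nonzero polynomial $p$ of degree at most $4$ satisfies
\[
\bigl|\{t\in J:|p(t)|\le\eps\sup\nolimits_J|p|\}\bigr|\ll\eps^{1/4}|J|,
\]
by Lagrange interpolation. Apply this to $\phi_\cE^2$ and sum over the pairs. We get $|U'|\ll(\rho X^3/\sigma)^{1/2}\le1/X$, provided that $C\ge C_2+5$. So (a) holds.
\end{proof}

\section{Uniform integrability of the theta series}\label{s:ui}

Put
\[
\theta(\tau)=\sum_{x\in\Z^4}e^{\pi i\tau Q[x]},\qquad
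\theta_0(\tau)=\int_{\R^4}e^{\pi i\tau Q[x]}\,dx=(\det Q)^{-1/2}(-i\tau)^{-2}.
\]
We need the following standard bound (compare \cite{Got,BGHM}):
\begin{equation}\label{e:weyl}
y\,|\theta(\tau)|\ll h_4(\tau)^{1/2}.
\end{equation}
To prove it, expand the square and apply Poisson summation to the inner sum:
\[
|\theta(\tau)|^2=\sum_{m\in\Z^4}e^{-\pi yQ[m]/2}\sum_{u\in\Z^4+m/2}e^{-2\pi yQ[u]}e(tu^\top Qm)
\le\frac{(\det Q)^{-1/2}}{(2y)^2}\sum_{w\in\Z^8}e^{-\pi|w|_\tau^2/2}.
\]
A ball of radius $R$ contains $O\bigl(\prod_j(1+R/\lambda_j)\bigr)$ lattice points. By \eqref{e:mink}, the last sum is $O(h_4)$.

For $y=1/T$ define
\[
\Phi_T(t)=y\bigl(\theta(t+iy)-\theta_0(t+iy)\bigr).
\]

\begin{pro}\label{p:ui}
Let $T$ range over $T\ge\max(2,\|Q\|,y_*)$.
\begin{itemize}
\item[(i)] We have $\int_I|\Phi_T|\,dt\ll\log T$.
\item[(ii)] For each $0<\eta<1$, the functions $\Phi_T$ with $T$ not $\eta$-exceptional are uniformly integrable on $I$.
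\end{itemize}
\end{pro}

\begin{proof}
If $\lambda_4(\tau)<1$, the integer vectors with $|w|_\tau<1$ span an isotropic subspace $W(\tau)$ of dimension $4$. It is locally constant on the open set $\{\lambda_4<1\}$, and $h_4(\tau)\asymp d_\tau(W(\tau))^{-1}$. The formula for $|w|_\tau$ shows the following, whenever $W(\tau)$ is defined:
\begin{itemize}
\item if $\operatorname{Im}\tau\ge y_*$, then $W(\tau)=\{m=0\}$;
\item if $\operatorname{Im}\tau\le1/\|Q\|$, then $W(\tau)\ne\{m=0\}$;
\item if $W(\tau)=\{n=0\}$, then $|\tau|^2\le y_*\operatorname{Im}\tau$.
\end{itemize}

\emph{The neighbourhood of $0$.}
Let $\tau=t+iy$ with $y=1/T$, and put $\ell=y/|\tau|^2$. If $\ell\ge1/y_*$, the inversion formula $\theta(\tau)=\theta_0(\tau)\sum_me^{-\pi iQ^{-1}[m]/\tau}$ gives
\[
|\Phi_T(t)|\ll\ell\sum_{m\ne0}e^{-\pi\ell Q^{-1}[m]}\ll1 .
\]
If $\ell<1/y_*$, then $y|\theta_0(\tau)|\ll1$. Let $I'=\{t\in I:\ell<1/y_*\}$ and $f(t)=h_4(t+iy)^{1/2}$. By \eqref{e:weyl},
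\begin{equation}\label{e:Phi}
|\Phi_T|\ll1+f\,\mathbf 1_{I'}\quad\text{on }I .
\end{equation}

\emph{Decomposition by the length of the cusp excursion.}
For $t\in I'$, let $r(t)$ be the least integer $r\ge0$ with $\lambda_4(t+i2^ry)\ge1/2$. Suppose that $r\ge1$ and that $\lambda_4(t+i2^jy)<1/2$ for all $0\le j<r$. Then $\lambda_4<2^{-1/2}$ on the vertical segment from $t+iy$ to $t+i2^ry$. So $W(\cdot)$ is constant on this segment, and it is neither $\{m=0\}$ nor $\{n=0\}$. In particular $2^ry<y_*$. Thus $r(t)$ exists, and $2^{r(t)}\le y_*T$.

Let $I_r=\{t\in I':r(t)=r\}$, and write $Y=2^ry$ and $\gamma=2^{-r}$. For $t\in I_r$ we have
\begin{equation}\label{e:entry}
h_4(t+iY)^{1/2}\ll\lambda_1(t+iY)^{-3/2}.
\end{equation}
Also $f(t)\le2^rh_4(t+iY)^{1/2}$ by \eqref{e:lip}. By Lemma \ref{l:moment} and H\"older's inequality, every measurable $S\subset I$ satisfies
\begin{equation}\label{e:holder}
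\int_S\lambda_1(t+iY)^{-3/2}\,dt\ll|S|^{1/7},\qquad\text{and hence}\qquad\int_{S\cap I_r}f\,dt\ll2^r|S|^{1/7}.
\end{equation}

Now let $r\ge1$. Partition $I$ into equal cells whose length is $\asymp Y$ and at most $Y/4$. Let $J$ be a cell that contains a point $t_0\in I_r$. Put $\tau_0=t_0+iY$ and $W=W(\tau_0)$. For $t\in J$ we have $\lambda_4(t+iY)<\frac54\,2^{-1/2}<1$, so $W(t+iY)=W$. Therefore $W(t+iy)=W$ for all $t\in J\cap I_r$. For such $t=t_0+Ys$, Lemma \ref{l:roots} and \eqref{e:entry} give
\begin{equation}\label{e:cell}
f(t)\ll\lambda_1(\tau_0)^{-3/2}\,\gamma\prod_{j=1}^4\kappa_j(s)^{1/2}.
\end{equation}
We have $\prod_j\kappa_j^{1/2}\le\sum_j\kappa_j^2$, and $\lambda_1(t+iY)\asymp\lambda_1(\tau_0)$ on $J$. So \eqref{e:kappa} with $\beta=2$ gives
\begin{equation}\label{e:cell1}
\int_{J\cap I_r}f\,dt\ll\int_J\lambda_1(t+iY)^{-3/2}\,dt .
\end{equation}
Summing over the cells gives $\int_{I_r}f\,dt\ll1$. There are $O(\log T)$ values of $r$, so (i) follows.

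\emph{A saving for long excursions.}
Let $C$ be as in Proposition \ref{p:sparse}, and put
\[
\nu=\frac{\eta}{2(C+1)},\qquad X=2^{\nu r},\qquad\rho=\gamma X .
\]
Then $\rho\le X^{-C}$, $\rho Y=X/T$, and $X^{C+1}\le(y_*T)^{\eta/2}\le T^\eta$. Alternative (b) of the proposition would thus make $T$ $\eta$-exceptional. Assume that $T$ is not $\eta$-exceptional and that $X\ge X_0$. Then (a) holds. So the cells that contain a $(Y,\rho)$-resonant point have total length $O(1/X)$. By \eqref{e:cell1} and \eqref{e:holder}, they contribute $O(X^{-1/7})$ to $\int_{I_r}f\,dt$.

Let $J$ be a cell with no resonant point, and let $t\in J\cap I_r$. The space $W$ is not $\{n=0\}$, and it contains four independent integer vectors of norm less than $1$ at $t+iY$. Since $t$ is not resonant, the last statement of Lemma \ref{l:roots} shows that some $\zeta_j$ is either infinite, or real with $|t-\zeta_j|>\rho Y$. For this $j$ we have $\kappa_j(s)\ll1/\rho$. Hence
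\[
\prod_{j=1}^4\kappa_j(s)^{1/2}\ll\rho^{-1/2}\sum_{j=1}^4\kappa_j(s)^{3/2}.
\]
Insert this in \eqref{e:cell} and use \eqref{e:kappa} with $\beta=3/2$. This improves \eqref{e:cell1} by the factor $(\gamma/\rho)^{1/2}=X^{-1/2}$.

Altogether $\int_{I_r}f\,dt\ll X^{-1/7}=2^{-\nu r/7}$. With \eqref{e:Phi} and \eqref{e:holder}, we obtain for every large $r_0$ and every measurable $S\subset I$
\[
\int_S|\Phi_T|\,dt\ll_\eta|S|+2^{r_0}|S|^{1/7}+2^{-\nu r_0/7},
\]
uniformly in non-exceptional $T$. This proves (ii).
\end{proof}

\section{Cancellation, and the proof of Theorem \ref{t:asym}}\label{s:ratner}

We use two known results. Let $\mathsf G$ be a connected Lie group and $\Gamma$ a lattice in $\mathsf G$. Let $\mathsf H\subset\mathsf G$ be a connected Lie subgroup with finite centre that is locally isomorphic to $\mathrm{SL}_2(\R)$. Let $\mathsf n(t)$ and $\mathsf a(y)$ be the one-parameter subgroups of $\mathsf H$ corresponding to $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(y^{1/2},y^{-1/2})$. Let $x\in\Gamma\backslash\mathsf G$.

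\begin{itemize}
\item (Ratner \cite{Rat}; Shah \cite[Theorem 1.4]{Sha}.) The closure of $x\mathsf H$ is an orbit of a closed subgroup containing $\mathsf H$, and it carries a probability measure $\mu$ invariant under that subgroup. For $\psi\in L^1(\R)$ and bounded continuous $F$,
\begin{equation}\label{e:shah}
\lim_{y\to0}\int\psi(t)F(x\mathsf n(t)\mathsf a(y))\,dt=\int\psi\,dt\int F\,d\mu .
\end{equation}
(Convergence along a geometric sequence of $y$ implies the full limit, because $\mu$ is $\mathsf a$-invariant.)
\item (Howe--Moore \cite{HM}.) For $F\in L^2(\mu)$, the matrix coefficient $\langle F(\cdot\,\mathsf n(s)),F\rangle$ converges as $|s|\to\infty$. The limit is the squared norm of the projection of $F$ to the $\mathsf H$-invariant functions.
\end{itemize}

The next lemma holds whichever orbit closure occurs.

\begin{lem}\label{l:twist}
For every bounded continuous $\chi:\C\to\C$ and every $\psi\in L^1(\R)$,
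\[
\lim_{y\to0}\int\psi(t)\,\chi\bigl(y\theta(t+iy)\bigr)\,e^{-\pi it/y}\,dt=0 .
\]
\end{lem}

\begin{proof}
Let $\mathsf G$ be the metaplectic double cover of $\mathrm{Sp}_8(\R)$. Its elements are pairs $(g,j)$, where $g=\left(\begin{smallmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{smallmatrix}\right)$ and $j(Z)$ is a holomorphic square root of $\det(g_{21}Z+g_{22})$ on the Siegel half-space of degree $4$. Let $\vartheta(Z)=\sum_{m\in\Z^4}e^{\pi iZ[m]}$. For $g$ in a subgroup of finite index in $\mathrm{Sp}_8(\Z)$, the function $\vartheta(gZ)$ equals $j(Z)\vartheta(Z)$ times an eighth root of unity \cite[Chapter II, \S5]{Mum}. This root of unity is a character of the group of such pairs $(g,j)$. Its kernel $\Gamma$ is a lattice in $\mathsf G$, and
\[
\Theta(g,j)=\vartheta(g\cdot i\,\mathrm{Id})/j(i\,\mathrm{Id})
\]
is a continuous function on $\Gamma\backslash\mathsf G$.

Embed $\mathrm{SL}_2(\R)$ in $\mathrm{Sp}_8(\R)$ by scalar blocks, and let $\mathsf H$ be the identity component of its preimage in $\mathsf G$. Let $x$ be the coset of $\operatorname{diag}(Q^{1/2},Q^{-1/2})$, taken with positive $j$. Then
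\[
\Theta(x\mathsf n(t)\mathsf a(y))=(\det Q)^{1/4}\,y\,\theta(t+iy).
\]
So the integral in the lemma is $\mathcal I(y)=\int\psi(t)F(x\mathsf n(t)\mathsf a(y))e^{-\pi it/y}\,dt$ for a bounded continuous $F$.

For $R>0$ put $F_R(z)=R^{-1}\int_0^RF(z\mathsf n(s))e^{-\pi is}\,ds$. In $\mathcal I(y)$, replace $t$ by $t+ys$ and average over $0\le s\le R$. We have $\mathsf n(t+ys)\mathsf a(y)=\mathsf n(t)\mathsf a(y)\mathsf n(s)$, and translation is continuous in $L^1(\R)$. So for fixed $R$,
\[
\mathcal I(y)=\int\psi(t)F_R(x\mathsf n(t)\mathsf a(y))e^{-\pi it/y}\,dt+o(1).
\]
Applying \eqref{e:shah} to $|\psi|$ and $|F_R|$ gives $\limsup_{y\to0}|\mathcal I(y)|\le\|\psi\|_1\|F_R\|_{L^2(\mu)}$. Finally,
\[
\|F_R\|_{L^2(\mu)}^2=R^{-2}\int_0^R\!\!\int_0^Re^{-\pi i(s-s')}\langle F(\cdot\,\mathsf n(s-s')),F\rangle\,ds\,ds' .
\]
By Howe--Moore the matrix coefficient is a constant plus a bounded function that tends to $0$ at infinity. Both parts contribute $o(1)$ as $R\to\infty$.
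\end{proof}

\begin{proof}[Proof of Theorem \ref{t:asym}, and of the upper bound in Theorem \ref{t:gaps}]
Let $\psi$ be continuous with compact support, and choose $I$ to contain the support. Let $\chi_R$ be the nearest-point projection of $\C$ onto the disc $|z|\le R$. It is $1$-Lipschitz, and $y\theta_0(t+iy)\to0$ as $y\to0$ for each $t\ne0$. By Lemma \ref{l:twist} and dominated convergence,
\[
\int\psi(t)\chi_R(\Phi_T(t))e^{-\pi itT}\,dt\to0\qquad(T\to\infty).
\]
By Proposition \ref{p:ui}(ii), $\int_I|\Phi_T-\chi_R(\Phi_T)|\,dt\to0$ as $R\to\infty$, uniformly in large non-exceptional $T$. Hence
\begin{equation}\label{e:minor}
\int\psi(t)\Phi_T(t)e^{-\pi itT}\,dt\to0
\end{equation}
as $T\to\infty$ through non-exceptional values. By Proposition \ref{p:ui}(i), this integral is $O(\log T)$ for all large $T$.

Let $\varphi(s)=\int\psi(t)e^{\pi its}\,dt$, and suppose that $\varphi\in L^1(\R)$. Since $\operatorname{vol}\{Q[x]\le u\}=c_Qu^2/2$, the integral in \eqref{e:minor} equals
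\[
\frac1T\sum_{x\in\Z^4}\varphi(Q[x]-T)e^{-\pi Q[x]/T}-c_Q\int_0^\infty\varphi(u-T)\,\frac uT\,e^{-\pi u/T}\,du .
\]
The last integral tends to $e^{-\pi}\int\varphi$, by dominated convergence.

The Beurling--Selberg construction gives functions $\varphi_-\le\mathbf 1_{(0,\delta]}\le\varphi_+$ of this type with $\int(\varphi_+-\varphi_-)$ arbitrarily small. On the shell, $e^{-\pi Q[x]/T}=e^{-\pi}+O(1/T)$. So $N_Q(T,\delta)/T\to c_Q\delta$ along non-exceptional $T$. A single majorant gives $N_Q(T,\delta)\ll T\log T$ for all large $T$.
\end{proof}

\section{Exceptional values of $T$}\label{s:exc}

In this section $G$ is a positive definite integral symmetric $4\times4$ matrix. Put $H=\|G\|\ge1$ and $D=\det G\le H^4$. For an integer $n\ge1$ let
\[
\mathfrak S(n)=\prod_p\sigma_p,\qquad\sigma_p=\lim_{k\to\infty}p^{-3k}\,\#\{x\bmod p^k:G[x]\equiv n\bmod p^k\}.
\]
We need Kloosterman's theorem with polynomial dependence on the form and on the size of a cap. The method is classical (see \cite{Klo}, \cite{HB} and \cite[Chapter 20]{IK}). We include the proof in order to track this dependence. In Proposition \ref{p:klo} and Lemma \ref{l:local}, implied constants depend only on $\eps$.

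\begin{pro}\label{p:klo}
Let $n\ge H$ and $1\le P\le\sqrt n$ be integers. Let $\xi\in\R^4$ satisfy $G[\xi]=n$, and put $w(x)=\exp(-2\pi G[x-\xi]/P^2)$. Then
\[
\sum_{x\in\Z^4,\ G[x]=n}w(x)=\mathfrak S(n)\,\mathfrak J+O\bigl(H^3n^{3/4+\eps}\bigr),\qquad\text{where }\ \mathfrak J\gg D^{-1/2}P^3n^{-1/2}.
\]
\end{pro}

\begin{proof}
The sum is $\int_0^1\mathcal S(\alpha)\,d\alpha$, where $\mathcal S(\alpha)=\sum_xw(x)e(\alpha(G[x]-n))$. In the Farey dissection of order $P$, the arc about $a/q$ has endpoints $a/q-1/(qq')$ and $a/q+1/(qq'')$. Here $q',q''\in(P,P+q]$ are determined by $q'\equiv\bar a$ and $q''\equiv-\bar a\pmod q$, and $\bar a$ is the inverse of $a$. So the sum equals
\[
\sum_{q\le P}\int_{|\beta|\le1/(qP)}\ \sum_{\substack{a\bmod q,\ (a,q)=1\\ \bar a\in\mathcal R(q,\beta)}}\mathcal S(a/q+\beta)\,d\beta .
\]
Here $\mathcal R(q,\beta)$ is a set of consecutive residues modulo $q$, and it contains all residues if $|\beta|<1/(2qP)$. By Poisson summation,
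\[
\mathcal S(a/q+\beta)=q^{-4}\sum_{c\in\Z^4}e(-an/q)\,g_q(a,c)\,V(\beta,c/q),
\]
where
\[
g_q(a,c)=\sum_{b\bmod q}e\Bigl(\frac{aG[b]+c\cdot b}q\Bigr),\qquad V(\beta,u)=\int_{\R^4}w(x)e\bigl(\beta(G[x]-n)-u\cdot x\bigr)\,dx .
\]

\emph{The exponential sums.}
For $h\in\Z$ put
\[
K_q(h,c)=\sum_{a\bmod q,\ (a,q)=1}e\bigl((h\bar a-an)/q\bigr)\,g_q(a,c).
\]
Write $q=q_0q_1$, where $(q_0,2D)=1$ and all prime factors of $q_1$ divide $2D$. By the Chinese remainder theorem, $K_q(h,c)=K_{q_0}(h',c')K_{q_1}(h'',c'')$ for suitable $h',c',h'',c''$. Diagonalizing $G$ modulo $q_0$ and completing the square gives
\begin{equation}\label{e:gauss}
g_{q_0}(a,c)=\Bigl(\frac D{q_0}\Bigr)q_0^2\;e\Bigl(-\frac{\overline{4aD}\,(\operatorname{adj}G)[c]}{q_0}\Bigr).
\end{equation}
So $K_{q_0}$ is $\pm q_0^2$ times a Kloosterman sum. Weil's bound gives $K_{q_0}\ll q_0^{5/2+\eps}(n,q_0)^{1/2}$. Differencing gives $|g_{q_1}(a,c)|^2\le q_1^4\,\#\{b\bmod q_1:2Gb\equiv0\}\le16Dq_1^4$, so $K_{q_1}\ll D^{1/2}q_1^3$. Detecting the condition $\bar a\in\mathcal R$ by additive characters costs a factor $\log 2q$. Hence for any set $\mathcal R$ of consecutive residues,
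\begin{equation}\label{e:sum}
\sum_{(a,q)=1,\ \bar a\in\mathcal R}e(-an/q)g_q(a,c)\ll D^{1/2}q^{3+\eps}b_q,\qquad b_q=q_0^{-1/2}(n,q_0)^{1/2}.
\end{equation}
For $Z\ge1$ we have, using $D\le n^4$,
\begin{equation}\label{e:bq}
\sum_{q\le Z}b_q\le\sum_{q_1}\sum_{d\mid n}\ \sum_{k\le Z/q_1}k^{-1/2}\ll Z^{1/2}\Bigl(\sum_{d\mid n}1\Bigr)\prod_{p\mid2D}(1-p^{-1/2})^{-1}\ll Z^{1/2}n^\eps .
\end{equation}

\emph{The integrals.}
Put $s=P^{-2}-i\beta$ and $\ell=(qP|s|)^{-2}$. The Gaussian integral gives
\[
|V(\beta,c/q)|=D^{-1/2}|2s|^{-2}\exp\Bigl(-\frac\pi2\,\ell\,G^{-1}[c-2q\beta G\xi]\Bigr).
\]
If $q\le P$ and $|\beta|\le1/(qP)$, then $\ell\ge1/2$. Since $G^{-1}[v]\ge|v|^2/H$, in this range
\[
\sum_c|V(\beta,c/q)|\ll D^{-1/2}H^2|s|^{-2}.
\]
Let $\beta_q=1/(4q\sqrt{Hn})$, which is less than $1/(2qP)$. If $|\beta|\le\beta_q$, then $|2q\beta G\xi|\le1/2$, and so
\[
\sum_{c\ne0}|V(\beta,c/q)|\ll D^{-1/2}H^2|s|^{-2}e^{-\pi\ell/(16H)}\ll D^{-1/2}H^3q^2P^2 .
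\]
Also $\int_{|\beta|>\beta_q}|s|^{-2}\,d\beta\le2/\beta_q$. Therefore each of the three quantities
\[
\int_{|\beta|\le\beta_q}\sum_{c\ne0}|V(\beta,c/q)|\,d\beta,\qquad
\int_{\beta_q<|\beta|\le1/(qP)}\sum_c|V(\beta,c/q)|\,d\beta,\qquad
\int_{|\beta|>\beta_q}|V(\beta,0)|\,d\beta
\]
is $O(D^{-1/2}H^3q\sqrt n)$.

\emph{The main term.}
Keep only the part with $c=0$ and $|\beta|\le\beta_q$, and then extend the integral to $\R$. By \eqref{e:sum} and \eqref{e:bq}, the total error is
\[
\ll H^3\sqrt n\sum_{q\le P}q^\eps b_q\ll H^3n^{3/4+2\eps}.
\]
What remains is $\mathfrak J\sum_{q\le P}q^{-4}K_q(0,0)$, where $\mathfrak J=\int_\R V(\beta,0)\,d\beta\ll D^{-1/2}P^2$. By \eqref{e:sum} and \eqref{e:bq}, the full series over $q$ converges absolutely, and its tail beyond $P$ is $O(D^{1/2}P^{-1/2}n^{2\eps})$. Its sum is the Euler product $\mathfrak S(n)$. So completing the series costs $O(n^{3/4+2\eps})$.

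By Fourier inversion, $\mathfrak J$ is the value at $n$ of the continuous density of the image of $w\,dx$ under $x\mapsto G[x]$. With $dA$ denoting surface measure, this gives
\[
\mathfrak J=\frac{D^{-1/2}}{2\sqrt n}\int_{|z|=\sqrt n}\exp\bigl(-2\pi|z-G^{1/2}\xi|^2/P^2\bigr)\,dA(z)\gg D^{-1/2}P^3n^{-1/2}.\qedhere
\]
\end{proof}

The point of the next lemma is that the exponent $3/4$ is less than $1$.

\begin{lem}\label{l:local}
Suppose that the entries of $G$ have no common factor and that $H$ exceeds an absolute constant. Then every interval $J\subset(0,\infty)$ of length $H^{3/4}$ contains an integer $n$ with $\mathfrak S(n)\gg H^{-12}n^{-\eps}$.
\end{lem}

\begin{proof}
Some entry of $G$ is odd. So some vector $x_0$, either a standard basis vector or a sum of two of them, satisfies $4\nmid G[x_0]$. Let $D'$ be the product of the odd primes dividing $D$. Let $k_1$ be the product of those odd primes modulo which $G$ has rank $1$. Then $k_1^3\mid D$, so $k_1\le H^{4/3}$.

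Modulo a prime $p\mid k_1$, the form represents the nonzero residues $n$ with $(\frac np)=\epsilon_p$, for some sign $\epsilon_p$. Modulo any other odd prime the form has rank at least $2$, so it represents all nonzero residues. Consider
\[
\Sigma=\sum_{\substack{n\in J,\ (n,D')=1\\ n\equiv G[x_0]\bmod32}}\ \prod_{p\mid k_1}\Bigl(1+\epsilon_p\Bigl(\frac np\Bigr)\Bigr).
\]
Expand the product as a sum over $k\mid k_1$, and remove the coprimality condition by M\"obius inversion over $d\mid D'$. There are $O(H^\eps)$ pairs $(k,d)$. The terms with $k=1$ give
\[
\frac{|J|}{32}\prod_{p\mid D'}\Bigl(1-\frac1p\Bigr)+O(H^\eps)\gg H^{3/4-\eps}.
\]
A term with $k>1$ vanishes if $(k,d)>1$. Otherwise it is a sum of the nonprincipal character $(\frac\cdot k)$ over an arithmetic progression whose difference $32d$ is prime to $k$. By the P\'olya--Vinogradov inequality it is $O(\sqrt k\log k)=O(H^{2/3+\eps})$. Hence $\Sigma>0$ for large $H$.

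So there is $n\in J$ with $n\equiv G[x_0]\pmod{32}$ that is a nonzero value of $G$ modulo every $p\mid D'$. For such $p$, any solution modulo $p$ is nonsingular, and Hensel's lemma gives $\sigma_p\ge p^{-3}$. The gradient $2Gx_0$ is not divisible by $8$, so Hensel's lemma also gives $\sigma_2\ge32^{-3}$.

For $p\nmid2D$, formula \eqref{e:gauss} gives $\sigma_p=\sum_{k\ge0}(\frac Dp)^kp^{-2k}c_{p^k}(n)$, where $c_q(n)$ is the Ramanujan sum. This is at least $1-p^{-2}$ if $p\nmid n$, and at least $1-p^{-1}$ if $p\mid n$. Therefore $\mathfrak S(n)\gg D^{-3}n^{-\eps}\ge H^{-12}n^{-\eps}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:gaps}]
Fix $0<\eta\le1/200$. It suffices to show that $N_Q(T,\delta)\gg T^{1-23\eta}$ for large $T$. Implied constants may now depend on $Q$, $\delta$ and $\eta$. By Theorem \ref{t:asym}, we may assume that $T$ is $\eta$-exceptional. Thus
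\[
Q=\alpha G+\Delta,\qquad H=\|G\|\le T^\eta,\qquad\|\Delta\|\le T^{-1+\eta}.
\]
For large $T$, the matrix $\alpha G$ is positive definite with eigenvalues $\asymp1$. After dividing $G$ by an integer, we may assume that $\alpha>0$ and that the entries of $G$ have no common factor. Then $G[x]\asymp H|x|^2$.

Since $Q$ is irrational, it has positive distance from any finite union of lines $\R G$ with $G$ integral. Hence
\begin{equation}\label{e:Hinf}
H\to\infty\quad\text{as }T\to\infty\text{ through exceptional values}.
\end{equation}

Choose $\xi_0\in\R^4$ with $Q[\xi_0]=T+\delta/2$. Then $G[\xi_0]\asymp HT$. By Lemma \ref{l:local} there is an integer $n=G[\xi_0]+O(H^{3/4})$ with $\mathfrak S(n)\gg H^{-12}T^{-\eta}$. Let $\xi$ be the positive multiple of $\xi_0$ with $G[\xi]=n$. Then
\begin{equation}\label{e:xi}
Q[\xi]=(T+\delta/2)\,n/G[\xi_0]=T+\delta/2+O(H^{-1/4}).
\end{equation}

Apply Proposition \ref{p:klo} with $P=\lfloor n^{1/2}T^{-3\eta}\rfloor$. Since $n\asymp HT$, the main term is
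\[
\gg H^{-12}T^{-\eta}\cdot H^{-2}\,n\,T^{-9\eta}\gg T^{1-23\eta}.
\]
The error is $O(T^{3/4+5\eta})$, which is of smaller order. The equation $G[x]=n$ has $O(T^2)$ integer solutions, and those with $G[x-\xi]>nT^{-4\eta}$ have weight at most $\exp(-2\pi T^{2\eta})$. All weights are at most $1$. So there are $\gg T^{1-23\eta}$ integer vectors $x$ with
\[
G[x]=n=G[\xi],\qquad|x-\xi|\ll T^{1/2-2\eta}.
\]
For each of them,
\[
Q[x]-Q[\xi]=(x-\xi)^\top\Delta(x+\xi)\ll T^{1/2-2\eta}\,T^{-1+\eta}\,T^{1/2}=T^{-\eta}.
\]
By \eqref{e:Hinf} and \eqref{e:xi}, all these vectors satisfy $T<Q[x]\le T+\delta$ once $T$ is large.
\end{proof}

\section{Proof of Theorem \ref{t:baire}}

For an integer $R\ge1$, let $\mathcal O_R$ be the set of positive definite $Q$ for which there are $T,T'>R$ with
\[
\#\{x\in\Z^4:T\le Q[x]\le T+1\}<T/R,\qquad\#\{x\in\Z^4:T'<Q[x]<T'+1\}>RT' .
\]
This set is open. By Baire's theorem it suffices to show that it is dense. The matrices $G/k$, with $k\ge1$ an integer and $G$ integral and positive definite with nonsquare determinant $D$, are dense. We show that each of them lies in $\mathcal O_R$.

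Let $r(n)=\#\{x\in\Z^4:G[x]=n\}$ and $\nu_M(b)=M^{-3}\#\{x\bmod M:G[x]\equiv b\bmod M\}$. Counting the points of each residue class in a large ellipsoid gives
\begin{equation}\label{e:avg}
\sum_{n\le Z,\ n\equiv b\bmod M}r(n)=\bigl(c_G\,\nu_M(b)+o(1)\bigr)\sum_{n\le Z,\ n\equiv b\bmod M}n\qquad(Z\to\infty).
\end{equation}
The function $\nu_M(b)$ is multiplicative in $M$. For $p\nmid2D$, put $\chi(p)=(\frac Dp)$. By \eqref{e:gauss},
\[
\nu_p(b)=1+\chi(p)(p^{-1}-p^{-2})\quad\text{if }p\mid b,\qquad\nu_p(b)=1-\chi(p)p^{-2}\quad\text{if }p\nmid b .
\]
Since $D$ is not a square, $\sum1/p$ diverges both over the primes with $\chi(p)=1$ and over those with $\chi(p)=-1$.

First let $M$ be a product of distinct primes with $\chi(p)=1$, and let $b=0$. We can make $\nu_M(0)$ arbitrarily large, so \eqref{e:avg} gives $\limsup r(n)/n=\infty$. This provides $T'=n/k-1/2$.

Next let $M=M_0\cdots M_k$ be a product of distinct primes with $\chi(p)=-1$, and choose $b$ with $b\equiv-j\pmod{M_j}$ for $0\le j\le k$. Then
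\[
\nu_M(b+j)\ll\prod_{p\mid M_j}(1-p^{-1}+p^{-2}).
\]
We can make these $k+1$ numbers arbitrarily small at the same time. So \eqref{e:avg} gives $\liminf\,(r(n)+\dots+r(n+k))/n=0$. This provides $T=n/k$. \qed

\end{document}
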